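\documentclass[11pt,oneside,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hol}{Hol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\re}{Re}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathcal{F}}
\renewcommand{\phi}{\varphi}
\newcommand{\kl}{{\Bbbk_\lambda}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\sloppy
\title[Riesz bases of reproducing kernels and of exponentials]
{Riesz bases of reproducing kernels in non-radial Fock type spaces and bases of exponentials in convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Riesz basis of reproducing kernels in a Hilbert space of entire functions with the division property obeys a linear growth estimate. We use it to characterize the Fock type spaces with regular, not necessarily radial, weights which have such bases. We also prove that the Smirnov space and the Bergman space of a Jordan domain have an unconditional basis of exponentials if and only if the domain is a convex polygon, and that a weighted $L^2$ space on a bounded interval has an unconditional basis of complex exponentials if and only if the weight is comparable to a constant.
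\end{abstract}

\maketitle

\section{Introduction and main results}

In what follows, $\FF\ne\{0\}$ is a Hilbert space of entire functions such that (i) $f/(\cdot-\lambda)\in\FF$ whenever $f\in\FF$ vanishes at $\lambda$ (the division property), and (ii) the point evaluations are continuous. Denote by ${\bf k}_z$ the reproducing kernel at $z$, and put $K(z)=\|{\bf k}_z\|^2$, $\Bbbk_z={\bf k}_z/\|{\bf k}_z\|$. By (i), the function $K$ has no zeros. A complete system $\{\kl\}_{\lambda\in\Lambda}$ is a Riesz basis if there are $A,B>0$ such that
\begin{equation}\label{riesz}
A\sum|c_\lambda|^2\le\Bigl\|\sum c_\lambda\kl\Bigr\|^2\le B\sum|c_\lambda|^2
\end{equation}
for all finite sums. We write $\kappa=B/A$. Note that $A\le1\le B\le\kappa$.

The basic examples are the Fock type spaces
$$
\FF_h=\Bigl\{f\in\Hol(\CC):\|f\|^2=\int_\CC|f|^2e^{-h}\,dm<\infty\Bigr\},
$$
where $h$ is a continuous real function and $m$ is the area measure, and the spaces of Laplace transforms. In the latter spaces, bases of reproducing kernels correspond to bases of exponentials $e_\lambda(\zeta)=e^{\lambda\zeta}$, $\lambda\in\CC$.

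Most of the results on the existence of such bases in $\FF_h$ concern radial weights. There are no bases for $h(z)=|z|^2$ (Seip \cite{S}). Borichev and Lyubarskii \cite{bl} found that for regular radial weights the transition occurs at $h(z)=(\log|z|)^2$. Baranov, Belov, and Borichev \cite{bbb} expressed it through the behaviour of $\psi''$, where $\psi(t)=h(e^t)$; see \cite{IY22,IY23,KO} for later developments. For non-radial weights, Marco, Massaneda, and Ortega-Cerd\`a \cite{MMO} excluded bases when $\Delta h$ is a doubling measure, and Isaev, Lutsenko, and Yulmukhametov \cite{ILY23} gave a sufficient condition for their existence.

Our starting point is a necessary condition which requires neither symmetry nor regularity. Let $D(a,R)$ be the closed disc with center $a$ and radius $R$.

\begin{theorem}\label{t1}
Let $\{\kl\}_{\lambda\in\Lambda}$ be a Riesz basis in $\FF$, and let $\omega$ be a positive Borel measure such that
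$$
\int_\CC\frac{|f|^2}{K}\,d\omega\le\|f\|^2,\qquad f\in\FF.
$$
Then, with an absolute constant $C$,
\begin{equation}\label{main}
\int_{D(a,R)}\min\bigl(\dist(z,\Lambda),R\bigr)\,d\omega(z)\le C\kappa R,\qquad a\in\CC,\ R>0.
\end{equation}
\end{theorem}

In $\FF_h$ we can always take $d\omega=Ke^{-h}\,dm$. For $h(z)=|z|^2$ this is a multiple of $m$, the left-hand side of \eqref{main} would be at least of order $R^2$, and we recover Seip's theorem.

For regular weights, \eqref{main} is the only obstruction. Consider $h\in C^2(\CC)$ such that
\begin{equation}\label{r1}
\Delta h\asymp\rho^{-2}\quad\text{for some positive Lipschitz function $\rho$ on $\CC$}.
\end{equation}
We call $h$ \emph{regular} if $\rho$ can be chosen of class $C^2$ and such that also
\begin{equation}\label{r2}
\Delta(h+\log\rho)\asymp\rho^{-2}.
\end{equation}

\begin{theorem}\label{t2}
Let $h$ be regular. The space $\FF_h$ has a Riesz basis of normalized reproducing kernels if and only if
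\begin{equation}\label{lin}
\sup_{a\in\CC,\,R>0}\ \frac1R\int_{D(a,R)}\sqrt{\Delta h}\,dm<\infty.
\end{equation}
The necessity holds under \eqref{r1} alone.
\end{theorem}

Condition \eqref{r2} is automatic if in \eqref{r1} we have $\Delta h\ge\rho^{-2}$ and the Lipschitz constant $\varepsilon$ of $\rho$ is less than an absolute constant. Indeed, smoothing at the scale $\rho/\varepsilon$ gives $\tilde\rho\asymp\rho$ with $|\Delta\log\tilde\rho|\le C\varepsilon^2\rho^{-2}$. The weights $c\log^2(2+|z|^2)$ are regular for all $c>0$. We do not know whether \eqref{r2} can be omitted in the sufficiency part.

For radial $h$ satisfying \eqref{r1}, condition \eqref{lin} means that $\psi''$ is bounded. In general it puts no restriction on the growth of $h$. For instance, $\rho(z)=\inf_{n\ge1}(\varepsilon_n+|z-2^n|)$ gives \eqref{lin} for arbitrary $\varepsilon_n\in(0,1/2)$, while the mass of $\Delta h$ in $D(2^n,1)$ is of order $\log(1/\varepsilon_n)$.

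Next we turn to exponentials. In 1975, Levin and Lyubarskii \cite{LL} constructed unconditional bases of exponentials in the Smirnov space $E^2(G)$ of an arbitrary convex polygon $G$. Isaev \cite{I} did the same for the Bergman space $A^2(G)$. The known negative results assume some curvature of the boundary. Lutsenko \cite{Lu} excluded bases in $E^2(G)$ when $\partial G$ contains a smooth curved arc (see also \cite{LS94}). Isaev and Yulmukhametov \cite{IY07} excluded them in $A^2(G)$ when the curvature of $\partial G$ exists and is non-zero at some point. These results do not cover general convex domains with singular curvature, such as polygons with infinitely many sides. Theorem~\ref{t1} leads to a complete answer.

\begin{theorem}\label{t3}
Let $G$ be a bounded Jordan domain. Let $X=A^2(G)$, or let $\partial G$ be rectifiable and $X=E^2(G)$. Then $X$ has an unconditional basis of exponentials if and only if $G$ is a convex polygon.
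\end{theorem}

The new part is the necessity. The proof shows, moreover, that the number of vertices is at most $C\kappa^2$, where $\kappa$ refers to the normalized basis and $C$ depends only on the ratio of the diameter of $G$ to its inradius.

The same question has been studied for the spaces $L^2(I,w\,dt)$ on an interval, with $\log w$ concave \cite{BMT,ILY16,IYY}. Isaev, Yulmukhametov, and Yunusov \cite{IYY} showed that a basis can exist only for $w\asymp1$, provided that its generating function satisfies an additional condition. We remove both this condition and the concavity. For real frequencies, that is, for $\Lambda\subset i\mathbb R$, the result is known \cite{Lai}.

\begin{theorem}\label{t4}
Let $I$ be a bounded interval, and let $w\in L^1(I)$, $w>0$ a.e. The space $L^2(I,w\,dt)$ has an unconditional basis $\{e^{\lambda t}\}_{\lambda\in\Lambda}$, $\Lambda\subset\CC$, if and only if $w,1/w\in L^\infty(I)$.
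\end{theorem}

\subsection{}\label{ss11}
We recall the form of the system $\{g_\lambda\}$ biorthogonal to a Riesz basis $\{\kl\}_{\lambda\in\Lambda}$. Fix $\lambda_0\in\Lambda$ and set $E(z)=(z-\lambda_0)g_{\lambda_0}(z)$. By (i), for every $\lambda\in\Lambda$ the function $E/(\cdot-\lambda)$ belongs to $\FF$. It vanishes on $\Lambda\setminus\{\lambda\}$, so by completeness $g_\lambda=a_\lambda E/(\cdot-\lambda)$ for some $a_\lambda\ne0$. From \eqref{riesz} and the expansion ${\bf k}_z=\sum\overline{g_\lambda(z)}\,\kl$ we get
\begin{equation}\label{dual}
\Bigl\|\sum c_\lambda g_\lambda\Bigr\|^2\le\frac1A\sum|c_\lambda|^2,\qquad K(z)\le B\sum|g_\lambda(z)|^2.
\end{equation}
Recall also that an unconditional basis in a Hilbert space becomes a Riesz basis after normalization.

We write $U\lesssim V$ if $U\le CV$ with $C$ independent of the variables involved, and $U\asymp V$ if $U\lesssim V\lesssim U$. Theorems~\ref{t1}--\ref{t4} are proved, in this order, in Sections~\ref{pt1}--\ref{pt4}. Sections~\ref{pt3} and \ref{pt4} do not depend on Section~\ref{pt2}.

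\section{Proof of Theorem~\ref{t1}}
\label{pt1}

The first inequality in \eqref{dual} is a two-weight estimate for a discrete Cauchy transform, and such estimates imply Muckenhoupt type conditions. This point of view is well known, see \cite{LS97,BMS}. The negative results in \cite{bl,bbb} rest on the norms of the individual functions $g_\lambda$. Here we use the Muckenhoupt condition at all scales and eliminate the two unknown weights by a maximal theorem.

Fix $D=D(a,R)$. We may assume that $\omega$ is carried by $D\setminus\Lambda$. Set
$$
\nu=\sum_{\lambda\in\Lambda}|a_\lambda|^2\delta_\lambda,\qquad d\sigma=\frac{|E|^2}K\,d\omega.
$$

\begin{lemma}\label{l1}
For all $b\in\CC$ and $t>0$,
\begin{equation}\label{a2}
\sigma(D(b,t))\int\frac{d\nu(\lambda)}{\max(t,|\lambda-b|)^2}\le\frac4A.
\end{equation}
In particular, $\sigma$ is finite, and $\sigma(D(b,t))\,\nu(D(b,t))\le4t^2/A$.
\end{lemma}

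\begin{proof}
For a finite sequence $c=\{c_\lambda\}$ put $Tc(z)=\sum c_\lambda a_\lambda/(z-\lambda)$. By \eqref{dual} and the assumption on $\omega$, we have $\|Tc\|_{L^2(\sigma)}\le A^{-1/2}\|c\|_{\ell^2}$. Let $c'_\lambda=(\lambda-b)c_\lambda$. Then
$$
\sum c_\lambda a_\lambda=(z-b)\,Tc(z)-Tc'(z).
$$
Taking the norms in $L^2(D(b,t),\sigma)$, we obtain
$$
\Bigl|\sum c_\lambda a_\lambda\Bigr|\,\sigma(D(b,t))^{1/2}\le\frac2{\sqrt A}\Bigl(\sum|c_\lambda|^2\max(t,|\lambda-b|)^2\Bigr)^{1/2},
$$
and \eqref{a2} follows by duality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t1}]
Let $\nu_0$ be the restriction of $\nu$ to $D(a,2R)$, let $\nu_1=\nu-\nu_0$, and put $U_j(z)=\int|z-\lambda|^{-2}\,d\nu_j(\lambda)$. The second inequality in \eqref{dual} gives $d\omega\le B(U_0+U_1)\,d\sigma$. Hence, the left-hand side of \eqref{main} does not exceed
\begin{equation}\label{two}
B\int\dist(z,\Lambda)\,U_0(z)\,d\sigma(z)+BR\int U_1\,d\sigma.
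\end{equation}
If $z\in D$ and $|\lambda-a|>2R$, then $|z-\lambda|\ge|\lambda-a|/2$. By \eqref{a2}, the second term in \eqref{two} is at most $16\kappa R$.

For $z$ in the support of $\sigma$, set
$$
M(z)=\sup_{t>0}\frac{\nu_0(D(z,t))}{\sigma(D(z,t))}.
$$
By Lemma~\ref{l1},
$$
\nu_0(D(z,t))^2\le M(z)\,\sigma(D(z,t))\,\nu(D(z,t))\le4t^2M(z)/A.
$$
Therefore, for $z\notin\Lambda$,
\begin{equation}\label{u0}
U_0(z)=2\int_{\dist(z,\Lambda)}^\infty\nu_0(D(z,t))\,\frac{dt}{t^3}\le\frac{4\sqrt{M(z)/A}}{\dist(z,\Lambda)}.
\end{equation}
The centered maximal function satisfies $\sigma\{M>s\}\le C\nu_0(\CC)/s$ for arbitrary finite measures, with an absolute constant \cite[Theorem~2.19]{Ma}. Thus,
\begin{multline*}
\int\sqrt M\,d\sigma\le\int_0^\infty\min\bigl(\sigma(\CC),C\nu_0(\CC)s^{-2}\bigr)\,ds\\
=2\bigl(C\sigma(\CC)\nu_0(\CC)\bigr)^{1/2}\le8R\sqrt{C/A},
\end{multline*}
where we applied Lemma~\ref{l1} to $D(a,2R)$. By \eqref{u0}, the first term in \eqref{two} is at most $32\sqrt C\kappa R$.
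\end{proof}

\section{Proof of Theorem~\ref{t2}}
\label{pt2}

The necessity follows from Theorem~\ref{t1} and an estimate of the kernel. For the sufficiency, we construct an entire function $E$ with $|E|^2\asymp e^h/\rho$ away from its zeros. Instead of atomizing a Riesz measure, we obtain $E$ as a sum of peak functions, adapting Donaldson's construction of transverse sections \cite{Do}.

Assume \eqref{r1}. After multiplying $\rho$ by a constant, we may suppose that its Lipschitz constant is at most $1/100$. Put
$$
D_a(s)=D(a,s\rho(a)),\qquad d(z,w)=\rho(z)+\rho(w)+|z-w|\asymp\rho(z)+|z-w|.
$$
On $D_a(2)$ we have $\rho\asymp\rho(a)$ and $d(\cdot,w)\asymp d(a,w)$. For $0<s\le1$, an \emph{$s$-net} is a maximal set $\Gamma$ such that the discs $D_a(s/3)$, $a\in\Gamma$, are disjoint. The discs $D_a(s)$, $a\in\Gamma$, then cover the plane.

Let $\phi\in C^2(\CC)$, $\Delta\phi\asymp\rho^{-2}$. Subtracting a Green potential, we find $H_a$ analytic inside $D_a(2)$ such that $\phi=2\re H_a+O(1)$ there, uniformly in $a$. The mean value inequality for $fe^{-H_a}$ gives, for fixed $s\le1$ and entire $f$,
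\begin{equation}\label{mv}
|f(a)|^2e^{-\phi(a)}\rho(a)^2\lesssim\int_{D_a(s)}|f|^2e^{-\phi}\,dm.
\end{equation}

The next lemma is of a standard type; compare \cite{MMO}.

\begin{lemma}\label{l2}
Let $\Delta\phi\asymp\rho^{-2}$ and $k\ge0$. There is $s_0\in(0,1)$ such that for every $a\in\CC$ some entire function $f$ satisfies, uniformly in $a$,
\begin{align*}
{\rm(a)}&\quad|f|^2e^{-\phi}\asymp1\quad\text{on }D_a(s_0),\\
{\rm(b)}&\quad\int_\CC|f(z)|^2e^{-\phi(z)}d(z,a)^k\,dm(z)\lesssim\rho(a)^{k+2},\\
{\rm(c)}&\quad|f(z)|^2e^{-\phi(z)}\rho(z)^2\lesssim\rho(a)^{k+2}d(z,a)^{-k},\qquad z\in\CC.
\end{align*}
\end{lemma}

\begin{proof}
By an affine change of variable, let $a=0$, $\rho(a)=1$. Then $\Delta\phi\ge2c(1+|z|)^{-2}$, with $c>0$ independent of $a$. This minorant is not integrable, so we can fix a smooth radial function $\eta$ with compact support such that $0\le\eta\le c(1+|z|)^{-2}$ and $\int\eta\,dm=2\pi(k+2)$. Its potential $v=\frac1{2\pi}\log|\cdot|*\eta$ equals $(k+2)\log(1+|z|)+O(1)$, and $\Phi=\phi-v$ satisfies $\Delta\Phi\ge c(1+|z|)^{-2}$.

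Let $\chi$ be a smooth function supported in the unit disc and equal to $1$ near $0$, and let $g=z^{-1}e^{H_0}\bar\partial\chi$. By H\"ormander's theorem \cite[Lemma~4.4.1]{Ho}, the equation $\bar\partial u=g$ has a solution with
$$
\int|u|^2e^{-\Phi}\,dm\lesssim\int\frac{|g|^2e^{-\Phi}}{\Delta\Phi}\,dm\lesssim1.
$$
The function $f=\chi e^{H_0}-zu$ is entire and satisfies (b). Now (c) follows from \eqref{mv}. Finally, $fe^{-H_0}$ is uniformly bounded in the unit disc and equals $1$ at the origin, which gives (a).
\end{proof}

Applying \eqref{mv} and Lemma~\ref{l2} with $\phi=h$, $k=0$, we get
\begin{equation}\label{ker}
K\asymp e^h\rho^{-2}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t2}: necessity]
Let $\{\kl\}_{\lambda\in\Lambda}$ be a Riesz basis. Insert the functions just used into the inequality $\sum|f(\lambda)|^2/K(\lambda)\le B\|f\|^2$. We see that the number of points of $\Lambda$ in $D_a(s_0)$ is bounded uniformly in $a$. Hence, $\dist(z,\Lambda)\gtrsim\rho(a)$ on at least half of $D_a(s_0/3)$.

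Consider a disc $D(b,R)$ with $R\ge\rho(b)$; for the other discs \eqref{lin} is trivial. Take an $s_0$-net, and let $\Gamma'$ consist of its points $a$ for which $D_a(s_0)$ meets $D(b,R)$. For these points, $\rho(a)\le2R$ and $D_a(s_0)\subset D(b,5R)$. Theorem~\ref{t1} with $d\omega=Ke^{-h}\,dm\asymp\rho^{-2}\,dm$ gives
$$
\int_{D(b,R)}\frac{dm}\rho\lesssim\sum_{a\in\Gamma'}\rho(a)\lesssim\int_{D(b,5R)}\min\bigl(\dist(z,\Lambda),5R\bigr)\,d\omega(z)\lesssim R,
$$
which is \eqref{lin}.
\end{proof}

To separate the zeros of $E$ we use the following local fact.

\begin{lemma}\label{l3}
For every $c_0\in(0,1)$ there is $\beta\in(0,1)$ with the following property. Let $F$ be analytic for $|\zeta|<5$, $|F|\le1$, $|F(0)|\ge c_0$, and let $0<t\le1$. Then for some $c\in\CC$, $|c|\le1$,
$$
|F(\zeta)+tc|+|F'(\zeta)|\ge\beta t,\qquad|\zeta|\le1.
$$
\end{lemma}

\begin{proof}
All constants here depend only on $c_0$. If $|F'|\le c_0/2$ in the unit disc, take $c=0$. Otherwise, since $|F'|\le1$ on $D(0,4)$, Jensen's formula bounds the number $n$ of the zeros $\zeta_i$ of $F'$ in $D(0,3)$. The maximum principle and Harnack's inequality, applied to $F'/\prod(\cdot-\zeta_i)$, give
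$$
|F'(\zeta)|\asymp\prod_{i=1}^n|\zeta-\zeta_i|,\qquad|\zeta|\le2.
$$
Comparing areas, we find $c$, $|c|\le1$, such that $|F(\zeta_i)+tc|\ge t/(n+1)$ for all $i$.

Let $|\zeta|\le1$. If $|\zeta-\zeta_i|\ge1$ for all $i$, then $|F'(\zeta)|\gtrsim1$. Otherwise, let $\zeta_j$ be the zero closest to $\zeta$. For $\xi\in[\zeta,\zeta_j]$ and all $i$ we have $|\xi-\zeta_i|\le2|\zeta-\zeta_i|$, whence $|F'(\xi)|\lesssim|F'(\zeta)|$. Thus,
$$
\frac t{n+1}\le|F(\zeta_j)+tc|\le|F(\zeta)+tc|+C|F'(\zeta)|,
$$
as required.
\end{proof}

\begin{lemma}\label{l4}
Let $h$ be regular. There is an entire function $E$ with simple zeros whose zero set $\Lambda$ satisfies $\dist(\lambda,\Lambda\setminus\{\lambda\})\gtrsim\rho(\lambda)$, $\lambda\in\Lambda$, and
\begin{equation}\label{mult}
|E(z)|\asymp\frac{e^{h(z)/2}}{\rho(z)^{1/2}}\,\min\Bigl(1,\frac{\dist(z,\Lambda)}{\rho(z)}\Bigr),\qquad z\in\CC.
\end{equation}
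\end{lemma}

\begin{proof}
\emph{Step 1: peak functions.} Write $[f]=|f|e^{-h/2}\rho^{1/2}$ and
$$
q(z,w)=\frac{d(z,w)^2}{\rho(z)\rho(w)}\ge1.
$$
By \eqref{r1} and \eqref{r2}, $|\Delta\log\rho|\lesssim\rho^{-2}$, and for a small $\gamma>0$ the function $\phi=h+(1+4\gamma)\log\rho$ satisfies $\Delta\phi\asymp\rho^{-2}$. Note that $|f|^2e^{-\phi}\rho^2=[f]^2\rho^{-4\gamma}$. Apply Lemma~\ref{l2} with $k=4+6\gamma$, and put $s=s_0/5$. After multiplication by constants, we get entire functions $f_a$ such that $[f_a]\asymp1$ on $D_a(5s)$ and
$$
[f_a](z)\lesssim\Bigl(\frac{\rho(z)}{\rho(a)}\Bigr)^{2\gamma}\Bigl(\frac{\rho(a)}{d(z,a)}\Bigr)^{2+3\gamma}=q(z,a)^{-\gamma}\,\frac{\rho(z)^\gamma\rho(a)^2}{d(z,a)^{2+\gamma}}.
$$
Let $\Gamma$ be an $s$-net. For $L\ge1$ and $z\in\CC$,
\begin{equation}\label{tail}
\sum_{a\in\Gamma,\ q(z,a)\ge L}[f_a](z)\lesssim L^{-\gamma}\int_\CC\frac{\rho(z)^\gamma\,dm(w)}{(\rho(z)+|z-w|)^{2+\gamma}}\lesssim L^{-\gamma}.
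\end{equation}
For an entire function $f$ and $a\in\Gamma$, set
$$
f^a(\zeta)=(f/f_a)(a+s\rho(a)\zeta),\qquad|\zeta|\le5,
$$
so that $|f^a(\zeta)|\asymp[f](a+s\rho(a)\zeta)$.

If $q(a,b)<L$, then $|a-b|<L\rho(a)$ and $\rho(b)>\rho(a)/L$. Given $a$, the number of such $b\in\Gamma$ is bounded by a constant depending on $L$. Hence, $\Gamma$ splits into finitely many classes $\Gamma_1,\dots,\Gamma_N$ such that $q(a,b)\ge L$ for distinct points of the same class. By \eqref{tail}, for every $\eta>0$ we can choose $L$ so large that all the entire functions
$$
S_j=\sum_{b\in\Gamma_j}c_bf_b,\qquad|c_b|\le1,
$$
satisfy, on $D(0,5)$,
\begin{equation}\label{col}
|S_j^a|\le C_1\quad(a\in\Gamma),\qquad|S_j^a-c_a|\le\eta\quad(a\in\Gamma_j).
\end{equation}
Here $C_1\ge1$ does not depend on $\eta$.

\emph{Step 2: a lower bound on the net.} Take the partition corresponding to $\eta=1/4$, and let $\delta=1/(8C_1)$. For $j=1,\dots,N$ in turn and $a\in\Gamma_j$, choose $c_a$ of modulus one with the same argument as $\sum_{i<j}\delta^iS_i^a(0)$ (any argument if this sum vanishes). Set $E_0=\sum_j\delta^jS_j$. By \eqref{col}, for $a\in\Gamma_j$ we have $|E_0^a|\le1/4$ and
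$$
|E_0^a(0)|\ge\delta^j(1-\eta-2C_1\delta)=\delta^j/2\ge2c_0,\qquad c_0:=\delta^N/4.
$$

\emph{Step 3: separation of the zeros.} Let $\beta$ correspond to $c_0$ in Lemma~\ref{l3}. Take a new partition, corresponding to $\eta=\beta/8$, and a new $\delta>0$ with $2C_1\delta\le\min(c_0,\beta/8)$. Define successively $E_j=E_{j-1}+\delta^jS_j$, $1\le j\le N$, where $c_a$, $a\in\Gamma_j$, is given by Lemma~\ref{l3} for $F=E_{j-1}^a$ and $t=\delta^j$. The lemma applies because $|E_{j-1}^a-E_0^a|\le c_0$.

Put $E=E_N$. For $a\in\Gamma_j$, by \eqref{col},
$$
|E^a-E_{j-1}^a-\delta^jc_a|\le\delta^j(\eta+2C_1\delta)\le\beta\delta^j/4\quad\text{on }D(0,5).
$$
By Cauchy's inequality, the derivative of this difference obeys the same bound on $D(0,1)$. Consequently, for all $a\in\Gamma$,
$$
|E^a|\le1\ \text{ on }D(0,5),\qquad|E^a|+|(E^a)'|\ge\beta\delta^N/2\ \text{ on }D(0,1).
$$
Let $|\zeta|\le1$. If $|E^a(\zeta)|$ is less than a suitable constant, then $|(E^a)'(\zeta)|\asymp1$. Since the second derivative is bounded, $E^a$ has exactly one zero in a disc of fixed radius about $\zeta$, and its distance to $\zeta$ is comparable to $|E^a(\zeta)|$. In the opposite case, $E^a$ has no zeros in a disc of fixed radius about $\zeta$. The discs $D_a(s)$ cover the plane, and the lemma follows.
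\end{proof}

\begin{proof}[Proof of Theorem~\ref{t2}: sufficiency]
Assume \eqref{lin}. Then the mean value of $1/\rho$ over a disc of radius $R$ is at most $C/\rho(z)$ for every $z$ in this disc. For $R\ge\rho(z)$ this follows from \eqref{lin}, and for $R<\rho(z)$ from the Lipschitz condition. Thus, $1/\rho$ is an $A_1$ weight. By the reverse H\"older inequality \cite[Chapter~V]{St}, there is $\varepsilon\in(0,1)$ such that
$$
\frac1{R^2}\int_{D(z,R)}\frac{dm}{\rho^{1+\varepsilon}}\lesssim\Bigl(\frac1{R^2}\int_{D(z,R)}\frac{dm}\rho\Bigr)^{1+\varepsilon}\lesssim R^{-1-\varepsilon}.
$$
Take $E$ and $\Lambda$ from Lemma~\ref{l4}. Summing over $R=2^n\rho(z)$, $n\ge0$, and using the separation of $\Lambda$, we obtain
\begin{equation}\label{schur}
\sum_{\lambda\in\Lambda}\frac{\rho(\lambda)^{1-\varepsilon}}{d(z,\lambda)}\lesssim\int_\CC\frac{dm(w)}{\rho(w)^{1+\varepsilon}d(z,w)}\lesssim\rho(z)^{-\varepsilon},\qquad z\in\CC.
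\end{equation}

By \eqref{mv}, \eqref{ker}, and the separation, $\sum|f(\lambda)|^2/K(\lambda)\lesssim\|f\|^2$. This is equivalent to the upper estimate in \eqref{riesz}.

Next, set
$$
g_\lambda(z)=\frac{K(\lambda)^{1/2}E(z)}{E'(\lambda)(z-\lambda)}.
$$
By \eqref{mult}, $|E'(\lambda)|\asymp e^{h(\lambda)/2}\rho(\lambda)^{-3/2}$, and therefore
$$
|g_\lambda(z)|e^{-h(z)/2}\lesssim\frac{\rho(\lambda)^{1/2}}{\rho(z)^{1/2}d(z,\lambda)}.
$$
The Cauchy--Schwarz inequality and two applications of \eqref{schur} give
$$
\Bigl\|\sum c_\lambda g_\lambda\Bigr\|^2\lesssim\int_\CC\sum_\lambda\frac{|c_\lambda|^2\rho(\lambda)^\varepsilon}{d(z,\lambda)}\,\frac{dm(z)}{\rho(z)^{1+\varepsilon}}\lesssim\sum|c_\lambda|^2.
$$
Since $\langle\sum c_\lambda g_\lambda,\sum c_\lambda\kl\rangle=\sum|c_\lambda|^2$, we get the lower estimate in \eqref{riesz}.

Finally, let $f\in\FF_h$ vanish on $\Lambda$, so that $f=EF$ with $F$ entire. Choose $s\in(0,1/2)$ such that the discs $D_\lambda(2s)$ are disjoint. By \eqref{mult}, $|F|^2/\rho$ is integrable outside the discs $D_\lambda(s)$. The integral of $|F|^2$ over $D_\lambda(s)$ does not exceed that over $D_\lambda(2s)\setminus D_\lambda(s)$. Hence, $\int_\CC|F|^2\rho^{-1}\,dm<\infty$. As $\rho(z)\lesssim1+|z|$, we conclude that $F=0$. Thus, $\{\kl\}_{\lambda\in\Lambda}$ is complete and is a Riesz basis.
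\end{proof}

\section{Proof of Theorem~\ref{t3}}
\label{pt3}

To every exposed point of $\overline G$ we attach a measure on a segment of length $R$ which contributes at least $cR$ to the left-hand side of \eqref{main}. For large $R$, the measures attached to different points almost do not interact. Theorem~\ref{t1} then bounds the number of exposed points.

Let $\mu\ne0$ be a finite positive measure with compact support, and let $X$ be the closed span of the exponentials in $L^2(\mu)$. For $\phi\in L^2(\mu)$ put $\widehat\phi(z)=\int\phi\,e_z\,d\mu$. Denote by $\widehat X$ the space of these entire functions, the norm of $\widehat\phi$ being that of the functional $f\mapsto\int\phi f\,d\mu$ on $X$. Every element of $\widehat X$ can be written as $\widehat\phi$ with $\|\widehat\phi\|=\|\phi\|_{L^2(\mu)}$. The map $e_z\mapsto{\bf k}_z$ extends to an antilinear isometry of $X$ onto $\widehat X$. Hence, $K(z)=\|e_z\|^2$, and $\{e_\lambda\}_{\lambda\in\Lambda}$ is an unconditional basis in $X$ exactly when $\{\kl\}_{\lambda\in\Lambda}$ is a Riesz basis in $\widehat X$. In the lemmas below, $\Lambda$ corresponds to such a basis. Define the probability measures
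$$
d\mu_z=|e_z|^2\,d\mu/K(z).
$$

\begin{lemma}\label{l5}
Let $\ell>0$, and let $J$ be a segment of length $|J|\ge1/\ell$. Suppose that for every $z\in J$ there is $p\in\CC$ with $\int e^{|\zeta-p|/\ell}\,d\mu_z(\zeta)\le M$. Then, for some $c=c(M)>0$, every disc $D(z,c/\ell)$, $z\in J$, contains at most $4B$ points of $\Lambda$, and
$$
\int_J\min\bigl(\dist(z,\Lambda),|J|\bigr)\,|dz|\ge\frac{c|J|}{64B\ell}.
$$
\end{lemma}

\begin{proof}
Let $c=(27M)^{-1/2}<1/4$, $r=c/\ell$, and $|u|\le r$. With $x=|\zeta-p|/\ell$ we have
$$
|e^{u(\zeta-p)}-1|^2\le c^2x^2e^{x/2}\le3c^2e^x.
$$
So the distance from $e^{u(\zeta-p)}$ to $1$ in $L^2(\mu_z)$ is at most $1/3$, and $|\langle\Bbbk_{z+u},\Bbbk_z\rangle|\ge1/2$. Since $\sum_\lambda|\langle\kl,\Bbbk_z\rangle|^2\le B$, the first claim follows. It implies that $\dist(\cdot,\Lambda)\ge r/(16B)$ on at least half of every subsegment of $J$ of length $r$. It remains to note that $J$ contains at least $|J|/(2r)$ such subsegments with disjoint interiors.
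\end{proof}

In the next two lemmas, $G$ is a bounded convex domain, and $\mu$ is either the area measure on $G$ or the arc length on $\partial G$. The polynomials are dense in $A^2(G)$ and in $E^2(G)$ (for the latter, see \cite[Chapter~10]{Du}), so that $X=A^2(G)$ or $X=E^2(G)$. By convexity, the arc length satisfies
\begin{equation}\label{len}
\mu(D(z,t))\le2\pi t,\qquad z\in\CC,\ t>0.
\end{equation}

\begin{lemma}\label{l6}
The space $\widehat X$ has the division property.
\end{lemma}

\begin{proof}
We may assume that $0\in G$. The operator $Vf(\zeta)=\int_0^\zeta f(s)\,ds$ is bounded on $X$. Indeed, $Vf(\zeta)=\zeta\int_0^1f(t\zeta)\,dt$, and the dilations $f\mapsto f(t\,\cdot)$, $0<t\le1$, are uniformly bounded on $A^2(G)$. In the case of $E^2(G)$, Cauchy's formula gives
$$
Vf(\zeta)=\frac1{2\pi i}\int_{\partial G}f(s)\log\frac s{s-\zeta}\,ds,\qquad\zeta\in G,
$$
where the imaginary part of the logarithm is at most $\pi$ in modulus. By \eqref{len}, $\sup_G|Vf|\lesssim\|f\|$.

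Hence, $V_\lambda f=e_\lambda V(e_{-\lambda}f)$ is a bounded operator on $X$, and $V_\lambda e_z=(e_z-e_\lambda)/(z-\lambda)$. If $F(z)=\mathcal L(e_z)$ with $\mathcal L\in X^*$, and $F(\lambda)=0$, then $F(z)/(z-\lambda)=\mathcal L(V_\lambda e_z)$.
\end{proof}

A point $p\in\overline G$ is called exposed if, for some $\theta$ with $|\theta|=1$, we have $\re\theta(\zeta-p)<0$ for all $\zeta\in\overline G\setminus\{p\}$.

\begin{lemma}\label{l7}
Let $p$ be an exposed point, and let $\Omega$ be a neighborhood of $p$. For all large $R$ there is a measure $\omega$ on $D(0,2R)$ such that
\begin{align*}
{\rm(a)}&\quad\int\min\bigl(\dist(z,\Lambda),R\bigr)\,d\omega(z)\ge\frac R{CB},\\
{\rm(b)}&\quad\int\frac{|\widehat\phi|^2}K\,d\omega\le C\int_\Omega|\phi|^2\,d\mu+\varepsilon(R)\int|\phi|^2\,d\mu,\qquad\phi\in L^2(\mu).
\end{align*}
Here $\varepsilon(R)\to0$ as $R\to\infty$, and $C$ depends only on the ratio of $\diam G$ to the inradius $r_G$ of $G$.
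\end{lemma}

\begin{proof}
A translation of $G$ multiplies the normalized exponentials by unimodular constants, and a rotation of $G$ rotates the $z$-plane. So we may assume that $p=0$, $\theta=1$. Set
$$
G_n=\{\zeta\in\overline G:\re\zeta\ge-n/R\},\qquad\ell=\max_{\zeta\in G_1}|\zeta|,
$$
and let $d\omega=\ell\,dt$ on the real segment $[R,2R]$. For large $R$ we have $\ell\ge1/R$. By convexity, $G_n\subset nG_1\subset D(0,n\ell)$, $n\ge1$.

We claim that
\begin{equation}\label{cap}
\mu(G_1)\ge\ell\ \text{ for the arc length},\qquad\mu(G_1)\gtrsim\ell/R\ \text{ for the area}.
\end{equation}
The maximum defining $\ell$ is attained at an extreme point of $G_1$. This point lies on the arc $G_1\cap\partial G$, which also contains $0$. This proves the first estimate. Next, $G_1$ contains $(R\diam G)^{-1}\overline G$, and hence a disc of radius $r=r_G/(R\diam G)$. It also contains a point at distance at least $\ell/2$ from the center of this disc. So its area is at least $r\ell/2$, and \eqref{cap} is proved.

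By \eqref{len} and \eqref{cap} for the arc length, and by scaling for the area, we have $\mu(G_n)\le2\pi n^2\mu(G_1)$. Let $R\le t\le2R$. Then
\begin{equation}\label{kcap}
K(t)\ge e^{-4}\mu(G_1),
\end{equation}
and, splitting $\overline G$ into the sets $G_n\setminus G_{n-1}$, we get
$$
\int e^{|\zeta|/\ell}\,d\mu_t(\zeta)\le2\pi e^4\sum_{n\ge1}n^2e^ne^{-2(n-1)}.
$$
The right-hand side is an absolute constant, and Lemma~\ref{l5} gives (a).

For $g\in L^2(R,2R)$, put $\Psi(\zeta)=\int_R^{2R}g(t)e^{t\zeta}\,dt$. By Plancherel's theorem,
$$
\int_{\re\zeta<0}|\Psi|^2\,dm=\pi\int_R^{2R}|g(t)|^2\,\frac{dt}t\le\frac\pi R\|g\|_2^2.
$$
Also, $\Psi$ belongs to the Hardy space in the left half-plane, with norm $\sqrt{2\pi}\|g\|_2$. So for the arc length, \eqref{len} and the Carleson embedding theorem give $\int|\Psi|^2\,d\mu\lesssim\|g\|_2^2$. In view of \eqref{cap}, in both cases
$$
\int|\Psi|^2\,d\mu\lesssim\frac{\mu(G_1)}\ell\|g\|_2^2.
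$$
Since $\int_R^{2R}\widehat\phi\,g\,dt=\int\phi\,\Psi\,d\mu$, duality and \eqref{kcap} yield
$$
\int\frac{|\widehat\phi|^2}K\,d\omega\lesssim\frac\ell{\mu(G_1)}\int_R^{2R}|\widehat\phi(t)|^2\,dt\lesssim\int|\phi|^2\,d\mu.
$$
We apply this to the part of $\phi$ carried by $\Omega$. Let $\phi_1$ be the remaining part. There is $\eta>0$ such that $\re\zeta\le-\eta$ on $\overline G\setminus\Omega$. Hence,
$$
|\widehat\phi_1(t)|^2\le e^{-2\eta R}\mu(\CC)\int|\phi|^2\,d\mu,\qquad R\le t\le2R.
$$
By \eqref{cap} and \eqref{kcap}, $\int K^{-1}\,d\omega=O(R^2)$, and we obtain (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
For convex polygons, bases exist by \cite{LL} and \cite{I}. Conversely, let $\{e_\lambda\}_{\lambda\in\Lambda}$ be an unconditional basis in $X$.

First, $G$ is convex. Indeed, the function $\zeta\mapsto\sum|e^{\lambda\zeta}|^2/\|e_\lambda\|^2$ is convex, and it is finite on $G$ because the point evaluations are continuous on $X$. It is therefore locally bounded on the convex hull of $G$, and every element of $X$ extends analytically to this hull. Considering $(\zeta-\zeta_0)^{-1}$, $\zeta_0\notin\overline G$, we see that the hull lies in the interior of $\overline G$, which is $G$.

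Now let $p_1,\dots,p_N$ be distinct exposed points, with disjoint neighborhoods $\Omega_1,\dots,\Omega_N$. Let $\omega$ be the sum of the $N$ measures given by Lemma~\ref{l7} for the same $R$. If $R$ is large enough, then
$$
\int\frac{|F|^2}K\,d\omega\le2C\|F\|^2,\qquad F\in\widehat X,
$$
with $C$ independent of $N$. By Lemma~\ref{l6}, we can apply Theorem~\ref{t1} to the measure $\omega/(2C)$ and the disc $D(0,2R)$. Together with Lemma~\ref{l7}~(a), it gives $NR/B\lesssim\kappa R$. Thus, $N\lesssim\kappa B\le\kappa^2$. By Straszewicz's theorem, a compact convex set is the closed convex hull of its exposed points. Hence, $G$ is a polygon.
\end{proof}

\section{Proof of Theorem~\ref{t4}}
\label{pt4}

Let $I=(-1,1)$. If $w\asymp1$, then $\{e^{i\pi nt}\}_{n\in\mathbb Z}$ is an unconditional basis. For the converse, we first average over translations, as is customary for real frequencies (see, for instance, \cite{KNO}). This reduces the problem to a logarithmically concave weight, for which the division property holds and Theorem~\ref{t1} applies.

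We keep the notation from the beginning of Section~\ref{pt3}, with $d\mu=w\,dt$, and assume that $\{e_\lambda\}_{\lambda\in\Lambda}$ is an unconditional basis. Now $X=L^2(\mu)$, $K(x+iy)=K(x)$, and $\widehat X$ consists of the functions
$$
F(z)=\int_Ig(t)e^{zt}\,dt,\qquad\|F\|^2=\int_I\frac{|g|^2}w\,dt<\infty.
$$

\begin{lemma}\label{l8}
There is a locally finite positive measure $\tau$ on $\mathbb R$ such that the function
$$
W(t)=2\pi\int_{\mathbb R}\frac{e^{2xt}}{K(x)}\,d\tau(x)
$$
satisfies $A\le wW\le B$ a.e. on $I$.
\end{lemma}

\begin{proof}
Set $\omega_T=\frac1{2T}\int_{-T}^T\sum_\lambda\delta_{\lambda+iy}\,dy$. A Riesz basis is a frame with the same bounds, and the vertical translations are isometries of $\widehat X$. Therefore,
\begin{equation}\label{frame}
A\|F\|^2\le\int\frac{|F|^2}K\,d\omega_T\le B\|F\|^2,\qquad F\in\widehat X.
\end{equation}
By Lemma~\ref{l5} with $\ell=1$, $p=0$, the $\omega_T$-measures of the unit squares are uniformly bounded. So, along a sequence $T\to\infty$, the measures $\omega_T$ converge vaguely. The limit is invariant under the vertical translations, and hence has the form $d\tau(x)\,dy$.

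Let $0<b<b'<1$, and let $g$ be the indicator of a measurable set $S\subset[-b,b]$ on which $1/w$ is bounded. We have
$$
\int_{\mathbb R}|F(x+iy)|^2\,dy=2\pi\int_Se^{2xt}\,dt\lesssim e^{2b|x|},\qquad K(x)\gtrsim e^{2b'|x|}.
$$
Thus, $|F|^2/K\in L^1(m)$. Since $K(x+u)\le e^{2|u|}K(x)$, the mean value inequality shows that the suprema of $|F|^2/K$ over the squares of the unit lattice are summable. We can therefore pass to the limit in \eqref{frame} and obtain
$$
A\int_S\frac{dt}w\le\int_SW\,dt\le B\int_S\frac{dt}w.
$$
Since $S$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t4}]
The function $\log W$ is convex and finite on $I$. Replace $w$ by $1/W$. This changes the norms and the function $K$ by bounded factors and preserves the basis property. Now $w$ is logarithmically concave and extends continuously to $[-1,1]$. Put $p_x(t)=e^{2xt}w(t)/K(x)$. By the definition of $W$ and Plancherel's theorem,
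\begin{equation}\label{mix}
\int_{\mathbb R}p_x(t)\,d\tau(x)\asymp1\quad(t\in I),\qquad\iint\frac{|F(x+iy)|^2}{K(x)}\,d\tau(x)\,dy\asymp\|F\|^2.
\end{equation}

Let $w$ attain its maximum at $t_0\in[-1,1]$, and let $Vf(t)=\int_{t_0}^tf(s)\,ds$. Since $w(s)\ge w(t)$ for $s$ between $t_0$ and $t$, we have $|Vf(t)|^2w(t)\le2\|f\|^2$, so that $V$ is bounded on $X$. Moreover,
$$
e_\lambda V(e_{z-\lambda})=\frac{e_z-e^{(z-\lambda)t_0}e_\lambda}{z-\lambda}.
$$
As in Lemma~\ref{l6}, it follows that $\widehat X$ has the division property.

Extended by zero, $p_x$ is a logarithmically concave probability density on $\mathbb R$. Let $r=r(x)$ be its maximum, attained at a point $t_x$. At the distance $e/r$ from $t_x$ we have $p_x\le r/e$, since the total mass is one. By the concavity of $\log p_x$,
$$
p_x(t)\le r\exp\bigl(1-r|t-t_x|/e\bigr),\qquad t\in\mathbb R.
$$
Hence, $\int e^{r|t-t_x|/3}p_x(t)\,dt$ is bounded by an absolute constant.

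Fix $Y>0$. The function $r$ is bounded on $[-Y,Y]$. For large $R$ we apply Lemma~\ref{l5} with $\ell=3/r(x)$ to the segments $[x-iR,x+iR]$, $|x|\le Y$, and then Theorem~\ref{t1} to a multiple of $d\tau(x)\,dy$. We get
$$
R\int_{[-Y,Y]}r(x)\,d\tau(x)\lesssim\iint_{D(0,2R)}\min\bigl(\dist(x+iy,\Lambda),2R\bigr)\,d\tau(x)\,dy\lesssim R,
$$
with constants independent of $Y$. Thus, $\int_{\mathbb R}r\,d\tau<\infty$.

Since $p_x\le r(x)$, the integrals $\int_{|x|>Y}p_x(t)\,d\tau(x)$ tend to zero uniformly in $t$ as $Y\to\infty$. By \eqref{mix}, for some fixed $Y$ we have
$$
1\asymp\int_{[-Y,Y]}p_x(t)\,d\tau(x)=w(t)\int_{[-Y,Y]}\frac{e^{2xt}}{K(x)}\,d\tau(x)\asymp w(t),\qquad t\in I.
$$
By Lemma~\ref{l8}, the original weight is also comparable to a constant.
\end{proof}

\end{document}
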